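\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{times}
\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\newcommand{\m}{\mathfrak m}
\newcommand{\p}{\mathfrak p}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\N}{\mathbf N}
\newcommand{\sN}{\mathcal N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Exal}{Exal}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title{Cohen's structure theorem for henselian rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Excellent ring, henselian ring, quotient of a regular ring, complete intersection, continuum hypothesis}
\subjclass{13F40, 13J15, 13H05, 13D03, 03E50}

\begin{abstract}
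Is every excellent henselian local ring a quotient of a regular local ring, as complete local rings are? We show that this is true for rings of cardinality at most $\aleph_1$ and for rings of dimension at most one, and that it is false in general. The counterexample has cardinality $\aleph_2$ and consists of two regular surfaces crossing along a curve. For rings with residue field $\C$, the statement is equivalent to the continuum hypothesis. The same results hold for excellent complete intersections. The proofs rest on a descent of square-zero extensions from the completion, and on interpolation along uncountably many lines.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction.}

\subsection{} By I.~S.~Cohen's theorem of 1946 \cite{Co}, a complete noetherian local ring is a quotient of a regular local ring. We are concerned with the following extension of this statement, a problem studied by C.~Rotthaus (see \cite{R3} and the survey \cite{R4}).

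\begin{ques}\label{Q} Is every \emph{excellent henselian} local ring a quotient of a regular local ring? \end{ques}

Geometrically, one asks whether a singularity of an excellent scheme acquires a regular ambient space after henselization. The excellent henselian local rings are exactly those which satisfy Artin approximation \cite{Po}\cite{R2}, so that anything governed by finitely many polynomial equations descends to them from the completion. An ambient space is not an object of this kind.

There is a companion problem, which goes back to \cite[IV, 19.3]{EGA}. A local ring is called a \emph{complete intersection} if its completion is the quotient of a regular local ring by a regular sequence. One asks whether the ring itself has such a presentation or, equivalently, whether it is a quotient of a regular ring.

\subsection{} The answer to both questions is evidently positive for the local rings of algebraic and analytic geometry. It is also positive for $F$-finite rings of characteristic $p$, by a theorem of O.~Gabber \cite[Rem.~13.6]{Ga}.

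An arbitrary excellent local ring need not be a quotient of a regular ring, because it may lack a dualizing complex \cite{We}\cite{Ni}. This obstruction says nothing about our two questions. Complete intersections are Gorenstein. Excellent henselian local rings have dualizing complexes by a theorem of V.~Hinich \cite{Hi}, hence are quotients of Gorenstein rings by a theorem of T.~Kawasaki \cite{Ka}.

The closest earlier result is due to R.~Heitmann and D.~Jorgensen \cite{HJ}. They constructed a complete intersection domain of dimension $3$ which is not a quotient of a regular local ring, and proved that there is no such domain of dimension $1$. To our knowledge, no excellent example was known, and Question \ref{Q} remained open.

\medskip We answer both questions for excellent rings, and determine the least dimension and the least cardinality of a counterexample.

\begin{thm}\label{T1}
\begin{enumerate}
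\item Let $R$ be an excellent local ring which is henselian or a complete intersection. Assume that $R$ has cardinality $\leq\aleph_1$, or that $\dim R\leq 1$. Then $R$ is a quotient of an excellent regular local ring. This ring can be chosen henselian if $R$ is, and containing a field if $R$ does.
\item Over every prime field, there is an excellent henselian local algebra of cardinality $\aleph_2$, with completion of the form $K[[x,y,z]]/(xz)$ for a field $K$, which is not a quotient of any regular ring.
\end{enumerate}
\end{thm}

There are also excellent henselian \emph{domains} which are not quotients of regular rings (Prop.~\ref{dom}).

\subsection{}\label{model} The role of cardinality is already visible in the following special case. Suppose that $R$ receives a regular local homomorphism, with closed fibre a field, from a ring $R_0=Q_0/I$ with $Q_0$ regular. It is then enough to lift $R$ to a flat algebra over each $Q_0/I^n$, compatibly, and to pass to the limit. The obstructions lie in groups $\Ext^2_R(\Omega_{R/R_0},M)$.

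The module $\Omega_{R/R_0}$ is flat, so these groups vanish if $\dim R\leq1$ or if $R$ is countable. A flat module of cardinality $\aleph_1$ may well have projective dimension $2$. However, an excellent ring of cardinality $\aleph_1$ is the union of a continuous chain of countable subrings with \emph{regular} inclusions, and this keeps the projective dimension of the differentials down to $1$.

\subsection{} It remains to find $R_0$, that is, to treat countable rings. Write $\hat R=P/I$ with $P$ regular. We descend the thickenings $P/I^n$ one after the other. Comparing the conormal module of a polynomial presentation of $R$ with $I/I^2$ yields an exact sequence with flat cokernel (Lemma \ref{pure}). This sequence shows that $I/I^2$ comes from $R$ when $R$ is henselian. It also gives a Mittag-Leffler property for the square-zero extensions of the finitely generated subalgebras of $R$, which can therefore be glued when $R$ is countable.

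\subsection{} The counterexample is a fibre product $A\times_VB$ of two regular local rings of dimension $2$ over a discrete valuation ring. Here $A$ is a strict henselization of $k[[x,y]]$ and $V=A/xA$. The first-order neighbourhood of the curve in the second surface is twisted by a derivation $V\to\hat V/V$. Building noetherian rings from such derivations is an idea of D.~Ferrand and M.~Raynaud \cite{FR}.

In a regular ambient space, the conormal module of the first surface would be free, and the twist would extend from the curve to this surface. The extension would then be determined by its behaviour along $\aleph_1$ lines, too rigidly to match $\aleph_2$ independent choices made on the curve. The interpolation argument is a variant of the proof that, over an uncountable field, a function which is polynomial in each variable is a polynomial \cite{Ca}.

\subsection{} Since the work of B.~Osofsky \cite{Os}, it is known that projective dimensions can depend on the size of the continuum. The same turns out to be true of Question \ref{Q}.

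\begin{thm}\label{T2} The following statements are equivalent:
\begin{enumerate}
\item $2^{\aleph_0}=\aleph_1$.
\item Every excellent henselian local ring with residue field $\C$ is a quotient of a regular local ring.
\item Every excellent local complete intersection with residue field $\C$ is a quotient of a regular local ring.
\end{enumerate}
\end{thm}

The results on differentials and flat modules that we use are stated in the appendix.

\section{Preliminaries.}

\subsection{}\label{conv} Rings are commutative, and local rings are noetherian. A local ring $A$ is a \emph{G-ring} if $A\to\hat A$ is regular, that is, flat with geometrically regular fibres. It is \emph{excellent} if it is moreover universally catenary, which is automatic for Cohen--Macaulay rings. Both properties can be tested on the quotients by the minimal primes. An algebra of finite type over an excellent ring has closed singular locus \cite[IV, 7.8]{EGA}. We shall also use the following facts.

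\smallskip
$(a)$ If $A\to B\to C$ are maps of noetherian rings, with $A\to C$ regular and $B\to C$ faithfully flat, then $A\to B$ is regular \cite[Th.~32.1]{Ma}.

$(b)$ Let $A$ be a local ring, complete with respect to an ideal $J$. If $A/J$ is a G-ring, so is $A$ \cite{R1}. If $A/J$ is henselian, so is $A$.

\begin{lemma}\label{fib} Let $A_1\to A_0\leftarrow A_2$ be surjections of local rings. Then $A=A_1\times_{A_0}A_2$ is a local ring, and $\hat A=\hat A_1\times_{\hat A_0}\hat A_2$. If $A_1$ and $A_2$ are excellent and henselian, so is $A$. \end{lemma}

\begin{proof} In the exact sequence $0\to A\to A_1\times A_2\to A_0\to0$, the middle term is a noetherian $A$-module. Hence $A$ is noetherian. It is clearly local, and completing the sequence gives $\hat A$. The kernels of the two projections have zero product, so every prime contains one of them; this gives excellence. A simple residual root of a monic polynomial lifts uniquely to each $A_i$, hence lifts to $A$. \end{proof}

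\begin{lemma}\label{lim} Let $P$ be a complete regular local ring and $I$ a proper ideal. Let $(R_n)_{n\geq1}$ be a projective system of local rings with surjective transition maps, such that $(\hat R_n)$ is isomorphic to the system $(P/I^n)$. Then $Q=\varprojlim R_n$ is a regular local ring with completion $P$, and it is complete with respect to the kernel of $Q\to R_1$. \end{lemma}

\begin{proof} Let $J_n=\ker(R_n\to R_1)$. For $j\leq n$ we have $\ker(R_n\to R_j)=J_n^j$, since this holds after completion. By \cite[$0_{\rm I}$, 7.2.7, 7.2.8]{EGA}, $Q$ is noetherian and complete with respect to $J=\ker(Q\to R_1)$, and $Q/J^n=R_n$. Thus $Q$ is local and $\hat Q=\varprojlim\hat R_n=P$. \end{proof}

\subsection{} We next produce small subrings of an excellent local ring $(R,\m)$ by a L\"owenheim--Skolem argument. Choose once and for all
\begin{itemize}
\item a finite set of generators of $\m$;
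\item for each finite sequence in $R$, a finite set of generators of its module of relations;
\item for each finite family $f$ in a polynomial ring $R[X]=R[X_1,\dots,X_n]$, two finite families of polynomials whose classes in $R[X]/(f)$ generate, respectively, the nilradical and the radical ideal of the singular locus.
\end{itemize}
Call a subring $R'\subset R$ \emph{closed} if it contains
\begin{itemize}
\item the chosen generators of $\m$, and the inverses of the elements of $R'\setminus\m$;
\item the entries and coefficients of all the generators chosen for sequences and families defined over $R'$;
\item every root in $R$ of a monic polynomial over $R'$ which is a simple root modulo $\m$.
\end{itemize}
These conditions attach countably many elements to each finite subset of $R$. Hence every subset $\Sigma$ lies in a closed subring of cardinality $\leq\max(|\Sigma|,\aleph_0)$, and the union of a chain of closed subrings is closed.

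\begin{lemma}\label{LS} A closed subring $R'$ is a local G-ring, with maximal ideal $\m'=\m\cap R'$, and $\m'R=\m$. The map $R'\to R$ is regular, and so is any inclusion between closed subrings. If $R$ is henselian (resp.\ a complete intersection), so is $R'$. \end{lemma}

\begin{proof} The elements of $R'\setminus\m'$ are units of $R'$, and $\m'R=\m$. By the equational criterion, $R$ is flat over $R'$, hence faithfully flat. Therefore $R'$ is noetherian.

Let $L$ be a finite extension of the residue field of a prime of $R'$. Choose a finite $R'$-algebra $S'=R'[X]/(f)$ which is a domain with fraction field $L$, and put $S=R[X]/(f)\supset S'$. The nilradical of $S$ is generated by elements of $S'$, so $S$ is reduced. The ideal of its singular locus is then non-zero. This ideal is also generated by elements of $S'$, so it contains some non-zero $g\in S'$. Thus $R\otimes_{R'}L=S\otimes_{S'}L$ is a localization of the regular ring $S[1/g]$. This proves that $R'\to R$ is regular.

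Apply \ref{conv}$(a)$ to $R'\to\hat R'\to\hat R$, and to $R'\to R''\to R$ for $R''\supset R'$ closed. We find that $R'$ is a G-ring and that $R'\to R''$ is regular. The henselian property passes to $R'$ by the last condition in the definition. The complete intersection property descends along flat local maps \cite{Av}. \end{proof}

\section{Countable rings.}

\subsection{}\label{set} Let $\Lambda$ be a prime field or $\Z_{(p)}$. Let $P$ be a ring of power series in finitely many variables, over an extension field of $\Lambda$ in the first case and over a Cohen ring in the second. Then $\Lambda\to P$ is regular, and $P$ is formally smooth over $\Lambda$ for its adic topology.

Let $(A,\m,k)$ be a local $\Lambda$-algebra which is a G-ring, equipped with a presentation $\hat A=P/J$. Write $A=S/H$, where $S$ is a polynomial $\Lambda$-algebra in any number of variables, and lift $S\to\hat A$ to a map $S\to P$. Put
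$$\sN=H/H^2\otimes_A\hat A,\qquad \Omega=\Omega_{S/\Lambda}\otimes_S\hat A .$$
The lift induces a map $\alpha:\sN\to J/J^2$, and differentiation induces $d:\sN\to\Omega$.

\begin{lemma}\label{pure} The map $(\alpha,d):\sN\to J/J^2\oplus\Omega$ is injective, and its cokernel $F$ is flat over $\hat A$. \end{lemma}

\begin{proof} Let $M$ be an $\hat A$-module. By \ref{A1} and \ref{A2}, the two-term complexes
$$\sN\otimes M\to\Omega\otimes M,\qquad J/J^2\otimes M\to\Omega_{P/\Lambda}\otimes_PM$$
have homology $D_i(A/\Lambda,M)$ and $D_i(\hat A/\Lambda,M)$ respectively, for $i=0,1$. Since $A\to\hat A$ is regular, $D_1(\hat A/A,M)=D_2(\hat A/A,M)=0$. The map from the first complex to the second is therefore bijective on $D_1$ and injective on $D_0$. Taking its cone, we see that
$$0\to\sN\otimes M\to(J/J^2\oplus\Omega)\otimes M\to\Omega_{P/\Lambda}\otimes_PM$$
is exact for every $M$. Hence $(\alpha,d)$ is injective, and $F$ is a pure submodule of the flat module $\Omega_{P/\Lambda}\otimes_P\hat A$. So $F$ is flat. \end{proof}

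A map from a finite module to a flat module factors through a finite free module. Consequently,
\begin{equation}\label{lift}\text{\emph{every map from a finite $\hat A$-module to $F$ lifts to $J/J^2\oplus\Omega$.}}\end{equation}

\subsection{} Here are the two consequences that we need. Call an $\hat A$-module \emph{extended} if it is the completion of a finite $A$-module.

\begin{lemma}\label{ext} If $A$ is henselian, then $J/J^2$ is extended. \end{lemma}

\begin{proof} Let $\iota$ be the inclusion of $J/J^2$ in $J/J^2\oplus\Omega$. The induced map $J/J^2\to F$ has a lift $\iota'$ which factors through a finite free module. The difference $\iota-\iota'$ takes values in $\sN$, hence in $N_0\otimes_A\hat A$ for some finite submodule $N_0$ of $H/H^2$. Projecting back to $J/J^2$, we see that the identity of $J/J^2$ factors through $\hat N$, where $N=N_0\oplus A^r$ for some $r$.

Thus $J/J^2$ is the image of an idempotent $e$ of $\End_A(N)\otimes_A\hat A$. As $A$ is henselian, the reduction of $e$ modulo $\m$ lifts to an idempotent $e_0$ of the finite algebra $\End_A(N)$. Idempotents which are congruent modulo the radical are conjugate, so $J/J^2\cong e_0N\otimes_A\hat A$. \end{proof}

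From now on, \emph{assume that $A$ is countable}. Take $S=\Lambda[X_1,X_2,\dots]$, and let $A_j=S_j/H_j$ be the image in $A$ of $S_j=\Lambda[X_1,\dots,X_j]$. We write $\Exal$ for the module of square-zero extensions of $\Lambda$-algebras.

\begin{lemma}\label{ML} For every $A$-module $N$, the projective system $(\Exal(A_j,N))_j$ satisfies the Mittag-Leffler condition. \end{lemma}

\begin{proof} Put $\sN_j=H_j/H_j^2\otimes_{A_j}\hat A$ and $\Omega_j=\Omega_{S_j/\Lambda}\otimes_{S_j}\hat A$. These are finite $\hat A$-modules, with colimits $\sN$ and $\Omega$. With $M=N\otimes_A\hat A$, we have
$$\Exal(A_j,N)\otimes_A\hat A=\Exal(A_j,M)=\coker\big(\Hom(\Omega_j,M)\to\Hom(\sN_j,M)\big).$$
By faithful flatness, it suffices to treat the system $(\Exal(A_j,M))_j$.

Fix $j$. The cokernel of $\sN_j\to J/J^2\oplus\Omega_j$ maps to $F$. Lift this map by \eqref{lift}, and subtract the result from the natural map $J/J^2\oplus\Omega_j\to J/J^2\oplus\Omega$. We obtain
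$$(r,s):J/J^2\oplus\Omega_j\to\sN$$
such that $r\alpha+sd$ is the natural map $\sN_j\to\sN$. By finite presentation, such a pair exists with $\sN_{j'}$ in place of $\sN$, for all large $j'$.

The restriction to $\sN_j$ of any $\varphi:\sN_{j'}\to M$ is then $\varphi r\alpha+\varphi sd$. Hence the image of $\Exal(A_{j'},M)$ in $\Exal(A_j,M)$ is contained in the image of $\Hom(J/J^2,M)$. The reverse inclusion holds because $\alpha$ is defined on $\sN_{j'}$. So this image is independent of $j'$ for $j'$ large. \end{proof}

\subsection{} We can now descend a square-zero thickening of $\hat A$.

\begin{prop}\label{step} Suppose that $J=I^n$ for an ideal $I$ of $P$ and some $n\geq1$, and that $I^n/I^{n+1}$ is extended. Then there is a square-zero extension $A'\to A$ of $\Lambda$-algebras, with finitely generated kernel, and an isomorphism $P/I^{n+1}\cong\hat A'$ over $\hat A$. \end{prop}

\begin{proof} Identify $I^n/I^{n+1}$ with $\hat N$ for a finite $A$-module $N$, and put $\bar N=N/\m N$. Let $\varepsilon\in\Exal(\hat A,\hat N)$ be the class of $P/I^{n+1}$, and $\bar\varepsilon$ its image in $\Exal(\hat A,\bar N)$.

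Let $Y_j\subset\Exal(A_j,N)$ be the set of classes whose image in $\Exal(A_j,\bar N)$ is the restriction of $\bar\varepsilon$. The restriction of $\varepsilon$ lies in $\Exal(A_j,N)\otimes_A\hat A$, and $\hat A=A+\m\hat A$, so $Y_j$ is not empty. It is a coset of the image of $\Exal(A_j,\m N)$. By Lemma \ref{ML} applied to $\m N$, the system $(Y_j)$ satisfies the Mittag-Leffler condition, hence has non-empty limit.

An element of this limit is represented by an increasing sequence of extensions of the $A_j$ by $N$. Their union $A'$ is an extension of $A$ by $N$. It is a noetherian local ring, and $\hat A'$ is an extension of $\hat A$ by $\hat N$.

We have $D_1(\hat A/\Lambda,k)=D_1(A/\Lambda,k)=\varinjlim D_1(A_j/\Lambda,k)$. By \ref{A1}, a class in $\Exal(\hat A,\bar N)$ is therefore determined by its restrictions to the $A_j$. It follows that $\hat A'/\m\hat N$ has class $\bar\varepsilon$. In other words, there is a surjection $P\to\hat A'/\m\hat N$ over $\hat A$, which maps $I^n$ onto $\bar N$.

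By formal smoothness, this surjection lifts to $\psi:P\to\hat A'$. The $P$-linear map $I^n\to\hat N$ induced by $\psi$ is surjective by Nakayama's lemma. It kills $I^{n+1}$, because $I$ kills $\hat N$. It thus defines a surjective endomorphism of the finite module $I^n/I^{n+1}$, which must be bijective. Hence $\psi$ is surjective with kernel $I^{n+1}$. \end{proof}

\begin{thm}\label{count} Let $R$ be a countable local G-ring which is henselian or a complete intersection. Then $R$ is a quotient of a regular local ring, which can be chosen to contain a field if $R$ does. \end{thm}

\begin{proof} Let $\Lambda$ be the prime field of $R$ if $R$ contains a field, and otherwise $\Z_{(p)}$, where $p$ is the residue characteristic. By Cohen's theorem, $\hat R=P/I$ with $P$ as in \ref{set}.

Starting from $R_1=R$, we construct nilpotent thickenings $R_n$ of $R$ with $\hat R_n=P/I^n$. Suppose that $R_n$ has been constructed. It is a countable local G-ring, and it is henselian if $R$ is. The module $I^n/I^{n+1}$ is extended from $R_n$: if $R$ is a complete intersection, it is free over $\hat R$; if $R$ is henselian, it equals $(I^n/I^{2n})\otimes_{R_n}R$, and Lemma \ref{ext} applies. Proposition \ref{step} then provides $R_{n+1}$.

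By Lemma \ref{lim}, $\varprojlim R_n$ is a regular local $\Lambda$-algebra, and it surjects onto $R$. \end{proof}

\section{Rings of cardinality $\aleph_1$, and rings of dimension one.}

\subsection{} We first carry out the lifting argument of \ref{model}.

\begin{prop}\label{def} Let $(R_0,\m_0)\to(R,\m)$ be a regular local homomorphism with $\m_0R=\m$, such that $\Omega_{R/R_0}$ has projective dimension $\leq1$. Suppose that $R_0=Q_0/I$, with $Q_0$ regular local. Then $R=Q/IQ$ for some regular local $Q_0$-algebra $Q$ which is $I$-adically complete. \end{prop}

\begin{proof} Put $R_1=R$, and suppose given a flat $Q_0/I^n$-algebra $R_n$ with $R_n/IR_n=R$. By \ref{A2} and \ref{A3}, the obstruction to lifting it to a flat $Q_0/I^{n+1}$-algebra lies in
$$\Ext^2_R(\Omega_{R/R_0},\,R\otimes_{R_0}I^n/I^{n+1})=0 .$$
So we obtain a compatible system $(R_n)$. Its limit $Q$ is noetherian and $I$-adically complete, with $Q/I^nQ=R_n$ \cite[$0_{\rm I}$, 7.2.7, 7.2.8]{EGA}. It is local, and flat over $Q_0$ by the local criterion of flatness. Its closed fibre over $Q_0$ is the field $R/\m$, so $Q$ is regular \cite[Th.~22.3, 23.7]{Ma}. \end{proof}

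\subsection{} We now prove part (1) of Theorem \ref{T1}. Let $R_0$ be a countable closed subring of $R$. By Lemma \ref{LS} and Theorem \ref{count}, it is a quotient of a regular local ring $Q_0$, which contains a field if $R$ does. In view of Proposition \ref{def} and \ref{conv}$(b)$, it suffices to show that the flat module $\Omega_{R/R_0}$ has projective dimension $\leq1$.

If $\dim R\leq1$, this is \ref{A4}$(b)$.

If $|R|\leq\aleph_1$, write $R$ as the union of a chain $(R_\gamma)_{\gamma<\omega_1}$ of countable closed subrings, starting from $R_0$ and continuous at limit ordinals. Put
$$F_\gamma=\Omega_{R_\gamma/R_0}\otimes_{R_\gamma}R .$$
Since $R_\gamma\to R$ is regular, $D_1(R/R_\gamma,R)=0$, so $F_\gamma\to\Omega_{R/R_0}$ is injective. The $F_\gamma$ thus form a continuous exhaustive filtration of $\Omega_{R/R_0}$, with
$$F_0=0,\qquad F_{\gamma+1}/F_\gamma=\Omega_{R_{\gamma+1}/R_\gamma}\otimes_{R_{\gamma+1}}R .$$
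The map $R_\gamma\to R_{\gamma+1}$ is regular as well. Hence $\Omega_{R_{\gamma+1}/R_\gamma}$ is a countable flat module over a countable ring, and has projective dimension $\leq1$ by \ref{A4}$(a)$. This bound survives the flat base change to $R$, and \ref{A4}$(c)$ concludes the proof. \qed

\subsubsection*{Remark} Hinich's theorem can be recovered from this, in any cardinality. Indeed, $R_0$ has a dualizing complex, and its base change along the flat local map $R_0\to R$, whose closed fibre is a field, is dualizing.

\section{Two surfaces crossing along a curve.}

\subsection{}\label{field} Let $k=k_0(\Theta)$ be a purely transcendental extension of a prime field $k_0$, on a set $\Theta$ of at least $\aleph_2$ variables. Among them, single out distinct variables
$$a_n\ \ (n\geq1),\qquad s_\beta,\ t_\beta\ \ (\beta<\omega_2).$$
Let $K$ be a separable closure of $k$, and put
$$A=K\otimes_kk[[x,y]],\qquad V=A/xA=K\otimes_kk[[y]].$$
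The ring $A$ consists of the series in $\hat A=K[[x,y]]$ whose coefficients lie in a finite extension of $k$. It is a strict henselization of $k[[x,y]]$, hence a henselian regular local ring, and it is excellent \cite{Gr}. Similarly, $V$ is an excellent henselian discrete valuation ring, with completion $\hat V=K[[y]]$.

The degree of $K/k$ is infinite. Choose distinct members $c_1,c_2,\dots$ of a $k$-basis of $K$. The corresponding coordinate forms, applied to the coefficients of a series, define $k[[x,y]]$-linear maps $\pi_n:\hat A\to k[[x,y]]$. Put $\sigma=\sum_{n\geq1}c_ny^n$. Then
\begin{equation}\label{pi}\pi_n(\sigma)=y^n,\qquad\text{and for each }a\in A,\ \ \pi_n(a)=0\text{ for }n\gg0.\end{equation}
Finally, put
$$u(Z)=\sum_{n\geq1}a_nZ^n,\qquad u_\beta=u(t_\beta y)\in k[[y]].$$

\begin{lemma}\label{der} There is a derivation $\theta:V\to\hat V/V$, vanishing on $k[y]$, such that $\theta(u_\beta)$ is the class of $s_\beta\sigma$ for every $\beta<\omega_2$. \end{lemma}

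\begin{proof} Let $W$ be the $k((y))$-vector space of sequences in $k((y))$, modulo those which are eventually zero. Let $\partial/\partial a_n$ act on $k((y))$ through the coefficients. The sequence of these operators defines a derivation $\delta:k((y))\to W$. It kills $k(y)$, because an element of $k$ involves only finitely many variables, and
$$\delta(u_\beta)=\big((t_\beta y)^n\big)_n .$$
These vectors are linearly independent, by Vandermonde's determinant. Hence so are the $du_\beta$ in $\Omega_{k((y))/k(y)}$.

Now $\hat V/V$ is a vector space over the fraction field of $V$. There is therefore a $k(y)$-derivation $k((y))\to\hat V/V$ with the prescribed values. It extends to the fraction field of $V$, which is separable algebraic over $k((y))$. \end{proof}

\subsection{}\label{R} Consider the subring
$$T=\{\,v+wz\ :\ v\in V,\ w\in\hat V,\ w\bmod V=\theta(v)\,\}\ \subset\ \hat V[z]/(z^2).$$
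It contains $k[y]$, $z$ and the elements $u_\beta+s_\beta\sigma z$, and it is a square-zero extension of $V$ with kernel $zT=Vz$. So $T$ is an excellent henselian local ring of dimension $1$, whose maximal ideal is minimally generated by $y$ and $z$.

By part (1) of Theorem \ref{T1}, $T$ is a quotient of an excellent henselian regular local ring $B$ containing a field. After dividing by regular parameters lying in the kernel, we may assume that $\dim B=2$. Lifts $y',z'\in B$ of $y,z$ then form a regular system of parameters, and $B/z'B=V$. Define
$$R=A\times_VB .$$
By Lemma \ref{fib}, $R$ is an excellent henselian local ring with residue field $K$. Its maximal ideal is generated by
$$\mathbf x=(x,0),\qquad\mathbf y=(y,y'),\qquad\mathbf z=(0,z'),$$
and we have $\mathbf x\mathbf z=0$, $R/\mathbf zR=A$ and $R/\mathbf xR=B$. Denote by $\rho$ the composite $R\to B\to T$.

\begin{lemma}\label{node} Let $R'$ be a closed subring of $R$ containing $\mathbf x,\mathbf y,\mathbf z$ (for instance $R$ itself), with residue field $K'$. Then $R'$ is excellent and henselian, and $\hat R'\cong K'[[X,Y,Z]]/(XZ)$. \end{lemma}

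\begin{proof} By Lemma \ref{LS}, $R'$ is a henselian G-ring containing a field, and $R'\to R$ is faithfully flat with closed fibre a field. Hence $\mathbf x,\mathbf y,\mathbf z$ generate the maximal ideal of $R'$, and $R'/\mathbf xR'$ and $R'/\mathbf zR'$ have dimension $2$. The kernel of the resulting surjection $K'[[X,Y,Z]]\to\hat R'$ therefore contains $XZ$ and lies in $(X)\cap(Z)$. In particular $R'$ is Cohen--Macaulay, hence excellent. \end{proof}

\subsection{} Fix a subset $E\subset k^\times$ of cardinality $\aleph_1$, and consider the set of linear forms
$$\mathcal H=\{\lambda x:\lambda\in E\}\cup\{t_\beta y:\beta<\omega_2\}.$$
For distinct $h,h'\in\mathcal H$, define $v_{h,h'}\in k[[x,y]]$ by
$$u(h)-u(h')=(h-h')\,v_{h,h'}.$$
Choose elements $\mathbf a_n,\ \mathbf h,\ \mathbf u_h,\ \mathbf v_{h,h'}$ of $R$ whose images in $A$ are $a_n,\ h,\ u(h),\ v_{h,h'}$. Since $R\to A\times_VT$ is surjective, we can arrange that
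\begin{equation}\label{rho}\rho(\mathbf a_n)=a_n,\qquad\text{and}\qquad\rho(\mathbf h)=t_\beta y,\quad\rho(\mathbf u_h)=u_\beta+s_\beta\sigma z\quad\text{if }h=t_\beta y.\end{equation}
Let $\Sigma$ consist of these elements together with $\mathbf x,\mathbf y,\mathbf z$. It has cardinality $\aleph_2$.

\begin{thm}\label{T3} No closed subring $R'\subset R$ containing $\Sigma$ is a quotient of a regular ring. In particular, $R$ is not. \end{thm}

\begin{proof} Suppose the contrary. After localizing, we have a surjection $Q\to R'$ with $Q$ regular local. Lift the elements of $\Sigma$ to $Q$, keeping their names.

\smallskip We begin by extending the twist from the curve to the surface. Put $A'=R'/\mathbf zR'$ and $\p=\ker(Q\to A')$. The map $A'\to A$ is flat and local. Hence $A'$ is regular, so that $\p/\p^2$ is \emph{free} over $A'$. Moreover $\hat A'\to\hat A$ is injective, so that $\p\hat Q$ is the kernel of $\hat Q\to\hat A$.

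The map $\rho$ induces an $A'$-linear map $\p/\p^2\to Vz\cong A/xA$. By freeness, it lifts to $\p/\p^2\to A$. Extending scalars, we obtain a $\hat Q$-linear map
$$\ell:\p\hat Q=\p\otimes_Q\hat Q\to\hat A,\qquad\text{with }\ \ell(\p)\subset A.$$
If $\hat\rho:\hat Q\to\hat V[z]/(z^2)$ is the continuous extension of $\rho$, then $\hat\rho(q)=(\ell(q)\bmod x)\,z$ for all $q\in\p\hat Q$.

Put $U(Z)=\sum\mathbf a_nZ^n\in Q[[Z]]$. For $h\in\mathcal H$, the element $q_h=\mathbf u_h-U(\mathbf h)$ of $\hat Q$ maps to $0$ in $\hat A$. We may thus define
$$w_h=\ell(q_h)\in\hat A .$$
For $h=t_\beta y$, the choices \eqref{rho} give $\hat\rho(q_h)=s_\beta\sigma z$, whence
\begin{equation}\label{w1} w_{t_\beta y}\equiv s_\beta\sigma\pmod{x\hat A}.\end{equation}

\smallskip Next we compare the $w_h$ with one another. For $h\neq h'$, write $U(\mathbf h)-U(\mathbf h')=(\mathbf h-\mathbf h')\,g$, where $g\in\hat Q$ maps to $v_{h,h'}$. Then
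$$q_h-q_{h'}=\big(\mathbf u_h-\mathbf u_{h'}-(\mathbf h-\mathbf h')\mathbf v_{h,h'}\big)+(\mathbf h-\mathbf h')(\mathbf v_{h,h'}-g).$$
The first term lies in $Q$ and vanishes in $A$, so it belongs to $\p$. In the second, $\mathbf v_{h,h'}-g$ belongs to $\p\hat Q$. Applying $\ell$, we get
\begin{equation}\label{w2} w_h-w_{h'}\in A+(h-h')\hat A .\end{equation}

\smallskip It remains to see that \eqref{w1} and \eqref{w2} are incompatible. The elements of $E$ and the coefficients of the series $\pi_n(w_{\lambda x})$, for $\lambda\in E$ and $n\geq1$, involve a set $\Theta'\subset\Theta$ of at most $\aleph_1$ variables. Choose $\beta<\omega_2$ with $s_\beta\notin\Theta'$, and put $L=k_0(\Theta',t_\beta)$. Then $s_\beta\notin L$.

By \eqref{pi} and \eqref{w2}, for each $\lambda\in E$ we have
\begin{equation}\label{w3}\pi_n(w_{t_\beta y})\equiv\pi_n(w_{\lambda x})\pmod{(t_\beta y-\lambda x)\,k[[x,y]]}\end{equation}
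for all sufficiently large $n$. Since $E$ is uncountable, there is one $n$ for which \eqref{w3} holds for infinitely many $\lambda$.

Let $f(x,y)$ be the homogeneous component of degree $n$ of $\pi_n(w_{t_\beta y})$. The form $t_\beta y-\lambda x$ vanishes at $(x,y)=(t_\beta,\lambda)$, and $\pi_n(w_{\lambda x})$ has its coefficients in $L$. So $f(t_\beta,\lambda)\in L$ for infinitely many $\lambda\in L$. By Lagrange interpolation, all the coefficients of $f$ lie in $L$. But by \eqref{pi} and \eqref{w1}, the coefficient of $y^n$ in $f$ is $s_\beta$. This is a contradiction. \end{proof}

\subsection{} Part (2) of Theorem \ref{T1} follows: take a closed subring of cardinality $\aleph_2$ containing $\Sigma$, and apply Lemma \ref{node} and Theorem \ref{T3}.

\smallskip Let us deduce Theorem \ref{T2}. A local ring with residue field $\C$ embeds in its completion, so it has cardinality $2^{\aleph_0}$. Under the continuum hypothesis, part (1) of Theorem \ref{T1} thus gives statements (2) and (3). If the continuum hypothesis fails, a transcendence basis $\Theta$ of $\C$ over $\mathbf Q$ has cardinality $\geq\aleph_2$, and we may take $K=\C$ in \ref{field}. The ring $R$ of \ref{R} is then excellent and henselian, with completion $\C[[X,Y,Z]]/(XZ)$. By Theorem \ref{T3}, it contradicts both (2) and (3). \qed

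\subsection{} An integral example is obtained by placing the two surfaces in a regular fourfold, where they meet only at the closed point, and identifying the two copies of the curve.

\begin{prop}\label{dom} The ring $R$ is a quotient of an excellent henselian local domain $D$ of dimension $4$ with regular normalization. Consequently, $D$ is not a quotient of a regular ring. \end{prop}

\begin{proof} Choose a coefficient field of $\hat B$. This identifies the completions of $A[[y',z']]$ and of $B[[x,y]]$ with $P=K[[x,y,y',z']]$. Put $\mathfrak a=(y',z')$, $\mathfrak b=(x,y)$, and
$$R_n=\big(A[[y',z']]/\mathfrak a^n\big)\times_{P/(\mathfrak a^n+\mathfrak b^n)}\big(B[[x,y]]/\mathfrak b^n\big).$$
Both factors surject onto the artinian ring $P/(\mathfrak a^n+\mathfrak b^n)$. By Lemma \ref{fib}, $R_n$ is a local ring with completion $P/(\mathfrak a^n\cap\mathfrak b^n)=P/(\mathfrak a\mathfrak b)^n$.

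The map $R_{n+1}\to R_n$ is surjective: lift the two components of an element separately, and correct them by elements of $\mathfrak a^n$ and of $\mathfrak b^n$. By Lemma \ref{lim}, $Q=\varprojlim R_n$ is a regular local ring of dimension $4$, complete with respect to the kernel $J$ of $Q\to R_1=A\times_KB$.

Let $D\subset Q$ be the preimage of the subring $R\subset A\times_KB$. Since $A\times_KB$ is finite over $R$, $Q$ is finite over $D$. By the Eakin--Nagata theorem, $D$ is a noetherian local domain. It contains the non-zero ideal $J$ of $Q$, so its normalization is $Q$. It is $J$-adically complete and $D/J=R$, so it is a henselian G-ring by \ref{conv}$(b)$. Finally $\hat D\subset\hat Q$ is a domain, so $D$ is universally catenary \cite[Th.~31.6]{Ma}. \end{proof}

\subsubsection*{Remark} We do not know whether there is a normal example. Nor do we know whether there is an example with countable residue field when the continuum hypothesis fails.

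\section{Appendix: differentials and flat modules.}

We collect here, without proofs, the classical results used above.

\subsection{Andr\'e--Quillen homology.}\label{A1} (See \cite{An}\cite{Il}.) For a $\Lambda$-algebra $A$ and an $A$-module $M$, put $D_i(A/\Lambda,M)=H_i(L_{A/\Lambda}\otimes^{\mathbf L}_AM)$, where $L_{A/\Lambda}$ is the cotangent complex. These modules commute with filtered colimits of algebras. For $A\to B$ and a $B$-module $M$, they fit into a long exact sequence
$$\cdots\to D_{i+1}(B/A,M)\to D_i(A/\Lambda,M)\to D_i(B/\Lambda,M)\to D_i(B/A,M)\to\cdots$$
If $A=S/H$ and $D_1(S/\Lambda,M)=0$, for instance if $S$ is a polynomial algebra, this gives an exact sequence
$$0\to D_1(A/\Lambda,M)\to H/H^2\otimes_AM\to\Omega_{S/\Lambda}\otimes_SM\to D_0(A/\Lambda,M)\to0 .$$

The square-zero extensions of $A$ by $M$ are classified by $\Exal(A,M)=\Ext^1_A(L_{A/\Lambda},M)$. If $S$ is a polynomial algebra, then
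$$\Exal(A,M)=\coker\big(\Hom_S(\Omega_{S/\Lambda},M)\to\Hom_A(H/H^2,M)\big).$$
If $A\to k$ is a map to a field and $M$ is a $k$-vector space, then
$$\Exal(A,M)=\Hom_k(D_1(A/\Lambda,k),M).$$

\subsection{Regular homomorphisms.}\label{A2} If $A\to B$ is a regular homomorphism of noetherian rings, then $D_i(B/A,M)=0$ for all $i\geq1$ and all $B$-modules $M$. Equivalently, $L_{B/A}\simeq\Omega_{B/A}$ and this module is flat \cite[Suppl., Th.~30]{An}.

\subsection{Liftings.}\label{A3} Let $I$ be an ideal of a ring $Q_0$, and $R_n$ a flat $Q_0/I^n$-algebra. Put $R_0=Q_0/I$ and $R=R_n/IR_n$. Then $R_n$ lifts to a flat $Q_0/I^{n+1}$-algebra if and only if a certain class in $\Ext^2_R(L_{R/R_0},R\otimes_{R_0}I^n/I^{n+1})$ vanishes \cite[III, 2.1.3]{Il}.

If a local $\Lambda$-algebra $P$ is formally smooth for its adic topology, then local $\Lambda$-homomorphisms from $P$ lift along surjections of complete local $\Lambda$-algebras \cite[$0_{\rm IV}$, 19.3]{EGA}.

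\subsection{Projective dimension.}\label{A4}\mbox{}

$(a)$ A countably presented flat module has projective dimension $\leq1$ \cite[I, 3.2]{La}.

$(b)$ Over a noetherian ring of dimension $d$, a flat module has projective dimension $\leq d$ \cite[II, 3.2.7]{RG}.

$(c)$ Let a module be the union of a well-ordered continuous chain of submodules, starting from $0$, whose successive quotients have projective dimension $\leq d$. Then it has projective dimension $\leq d$ \cite[Prop.~3]{Au}.

\begin{thebibliography}{EGA}
\bibitem[An]{An} M. Andr\'e, \emph{Homologie des alg\`ebres commutatives}, Grundlehren 206, Springer, 1974.
\bibitem[Au]{Au} M. Auslander, On the dimension of modules and algebras III, Nagoya Math. J. 9 (1955).
\bibitem[Av]{Av} L. Avramov, Flat morphisms of complete intersections, Soviet Math. Dokl. 16 (1975).
\bibitem[Ca]{Ca} F. W. Carroll, A polynomial in each variable separately is a polynomial, Amer. Math. Monthly 68 (1961).
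\bibitem[Co]{Co} I. S. Cohen, On the structure and ideal theory of complete local rings, Trans. Amer. Math. Soc. 59 (1946).
\bibitem[EGA]{EGA} A. Grothendieck, J. Dieudonn\'e, \emph{\'El\'ements de g\'eom\'etrie alg\'ebrique} I, IV, Publ. Math. IH\'ES 4, 20, 24, 32 (1960--1967).
\bibitem[FR]{FR} D. Ferrand, M. Raynaud, Fibres formelles d'un anneau local noeth\'erien, Ann. Sci. \'Ecole Norm. Sup. 3 (1970).
\bibitem[Ga]{Ga} O. Gabber, Notes on some $t$-structures, in \emph{Geometric aspects of Dwork theory}, de Gruyter, 2004.
\bibitem[Gr]{Gr} S. Greco, Two theorems on excellent rings, Nagoya Math. J. 60 (1976).
\bibitem[HJ]{HJ} R. Heitmann, D. Jorgensen, Are complete intersections complete intersections?, J. Algebra 371 (2012).
\bibitem[Hi]{Hi} V. Hinich, Rings with approximation property admit a dualizing complex, Math. Nachr. 163 (1993).
\bibitem[Il]{Il} L. Illusie, \emph{Complexe cotangent et d\'eformations} I, Lecture Notes in Math. 239, Springer, 1971.
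\bibitem[Ka]{Ka} T. Kawasaki, On arithmetic Macaulayfication of Noetherian rings, Trans. Amer. Math. Soc. 354 (2002).
\bibitem[La]{La} D. Lazard, Autour de la platitude, Bull. Soc. Math. France 97 (1969).
\bibitem[Ma]{Ma} H. Matsumura, \emph{Commutative ring theory}, Cambridge University Press, 1986.
\bibitem[Ni]{Ni} J. Nishimura, A few examples of local rings I, Kyoto J. Math. 52 (2012).
\bibitem[Os]{Os} B. Osofsky, Homological dimension and the continuum hypothesis, Trans. Amer. Math. Soc. 132 (1968).
\bibitem[Po]{Po} D. Popescu, General N\'eron desingularization and approximation, Nagoya Math. J. 104 (1986).
\bibitem[RG]{RG} M. Raynaud, L. Gruson, Crit\`eres de platitude et de projectivit\'e, Invent. Math. 13 (1971).
\bibitem[R1]{R1} C. Rotthaus, Komplettierung semilokaler quasiausgezeichneter Ringe, Nagoya Math. J. 76 (1979).
\bibitem[R2]{R2} C. Rotthaus, Rings with approximation property, Math. Ann. 287 (1990).
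\bibitem[R3]{R3} C. Rotthaus, Homomorphic images of regular local rings, Comm. Algebra 24 (1996).
\bibitem[R4]{R4} C. Rotthaus, Excellent rings, Henselian rings, and the approximation property, Rocky Mountain J. Math. 27 (1997).
\bibitem[We]{We} D. Weston, On descent in dimension two and non-split Gorenstein modules, J. Algebra 118 (1988).
\end{thebibliography}

\end{document}
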